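\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\MT}{\operatorname{MT}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\ab}{\operatorname{ab}}

\begin{document}

\title{The adelic Galois image of an abelian variety}
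\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be any abelian variety over a number field $K$. We construct a reductive group $\bG$ over $\Q$ that maps by an isogeny onto every connected $\ell$-adic monodromy group of $A$. After a finite extension of $K$, the Galois group of $K(A[\ell^\infty])/K$ is exactly the image of $\bG(\Z_\ell)$ for all but finitely many $\ell$. This determines the adelic Galois image up to finite index and gives an exact formula for the degrees of the division fields. It extends to all abelian varieties the description by the reflex norm known in the CM case, and it implies Lang's conjecture on homotheties. The Mumford-Tate conjecture is not assumed.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}

This paper determines the Galois groups of the division fields $K(A[\ell^n])$, for $A$ an abelian variety of dimension $g$ over a number field $K$ and $\ell$ a large prime. Here and below, ``large'' means outside a finite set depending on $A/K$. When $A$ has complex multiplication, the Galois action on torsion points is expressed through the reflex norm. From this Ribet \cite{Ribet} obtained the order of growth of $[K(A[\ell^n]):K]$, and Lombardo \cite{Lombardo} obtained explicit bounds. For general $A$ these degrees were known only up to bounded factors, and in terms of algebraic groups that were not known to be independent of $\ell$. We show that they obey an exact law:

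\begin{theorem}\label{thm_Degrees}
Let $A$ be an abelian variety over a number field $K$. After replacing $K$ by a finite extension, there exist an integer $d$, a finite Galois extension of $\Q$, and a polynomial $P_c\in\Q[x]$ of degree $d$ for each conjugacy class $c$ of its Galois group, such that
\[
[K(A[\ell^n]):K]=\ell^{(n-1)d}\,P_{\operatorname{Frob}_\ell}(\ell)
\]
for all large primes $\ell$ and all $n\geq 1$.
\end{theorem}

Behind this formula lies a description of the Galois groups themselves. Write $G_{\ell^\infty}$ for the image of the representation $\rho_{\ell^\infty}:\Gal(\overline K/K)\to\operatorname{Aut}(T_\ell A)$. Let $\mathcal H_\ell$ be its Zariski closure, a group scheme over $\Z_\ell$, and let $H_\ell$ be the generic fibre of $\mathcal H_\ell$, the \emph{$\ell$-adic monodromy group}. Once $K$ is large enough, the Mumford-Tate conjecture predicts that $H_\ell=\MT(A)_{\Q_\ell}$. Serre's refinements of the conjecture \cite{SerreKyoto} also predict when the adelic image is open. Thus there are two questions: how $H_\ell$ varies with $\ell$, and which subgroup of $\mathcal H_\ell(\Z_\ell)$ is $G_{\ell^\infty}$. Our main result answers both.

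\begin{theorem}\label{thm_Main}
Let $A$ be an abelian variety over a number field $K$. After replacing $K$ by a finite extension, there exist a connected reductive group $\bG$, a finite central subgroup $\mathcal F$ and a central cocharacter $w$, all defined over $\Q$, and representations $\varrho_\ell:\bG_{\Q_\ell}\to\GL(V_\ell A)$, with the following properties.
\begin{enumerate}
\item For every prime $\ell$, the kernel of $\varrho_\ell$ is $\mathcal F$, its image is $H_\ell$, and $\varrho_\ell(w(x))$ is multiplication by $x$. Over $\Qb_\ell$, all the $\varrho_\ell$ come from a single representation of $\bG_{\Qb}$.
\item For all large $\ell$, the map $\varrho_\ell$ extends to an isogeny $\bG_{\Z_\ell}\to\mathcal H_\ell$, and
\[
G_{\ell^\infty}=\varrho_\ell\big(\bG(\Z_\ell)\big).
\]
\item The group $\Gal(K(A_{\mathrm{tors}})/K)$ is commensurable with the image under $(\varrho_\ell)_\ell$ of any compact open subgroup of $\bG(\Af)$.
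\end{enumerate}
\end{theorem}

The integral points of $\bG$ are taken in any fixed model. As the proof will show, $\mathcal F$ is the group of connected components of the kernel of a generalized reflex norm.

\begin{corollary}\label{cor_Main}
In the situation of theorem \ref{thm_Main}:
\begin{enumerate}
\item For all large $\ell$ and all $n\ge1$ we have
\[
[\mathcal H_\ell(\Z_\ell):G_{\ell^\infty}]=|\mathcal F(\F_\ell)|,\qquad [K(A[\ell^n]):K]=\frac{|\bG(\Z/\ell^n\Z)|}{|\mathcal F(\F_\ell)|}.
\]
\item The adelic image is open in $\prod_\ell\mathcal H_\ell(\Z_\ell)$ if and only if $\mathcal F$ is trivial.
\item (Lang's conjecture) The adelic image contains an open subgroup of the homotheties $\widehat{\Z}^\times$.
\end{enumerate}
\end{corollary}

\begin{remark}
Let us compare these statements with earlier work.
\begin{itemize}
\item If $A$ is simple of CM type, one can take for $\bG$ the torus of the reflex field modulo the identity component of the kernel of the reflex norm. Then $\mathcal F$ is the group whose order bounds the index in \cite[Theorem 1.3]{Lombardo}.
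\item For general $A$, Serre and Wintenberger \cite{SerreIV,Wintenberger} showed that the index of $G_{\ell^\infty}$ in $\mathcal H_\ell(\Z_\ell)$ is bounded. Zywina \cite{Zywina} bounded it in terms of $g$ for large $\ell$. It follows that $|\mathcal F|$ is bounded in terms of $g$.
\item Assuming the Mumford-Tate conjecture, Cadoret and Moonen \cite{CM} proved Serre's criterion for adelic openness. The role of central isogenies in this question was brought out by Serre and Wintenberger.
\item Lang's conjecture goes back to \cite{Lang}; see \cite{GM} for its history. Serre \cite{SerreIV} proved that the image contains all $c$-th powers of homotheties for some $c$. Wintenberger \cite{Wintenberger} proved the conjecture when $g\le4$ or the Mumford-Tate conjecture holds.
\item The group $\bG/\mathcal F$ is a common $\Q$-form of all the $H_\ell$. When $\operatorname{End}_{\overline K}(A)=\Z$, Pink \cite{Pink} had found such a form for a set of primes of density one, and Hui \cite{Hui} went further under additional hypotheses.
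\item We do not prove that $\bG/\mathcal F$ is the Mumford-Tate group, and we do not bound the finite set of excluded primes.
\end{itemize}
\end{remark}

What replaces the Mumford-Tate conjecture in our argument is the following weaker comparison. Let $\fm$ and $\fh_\ell$ be the Lie algebras of $\MT(A)$ and $H_\ell$.

\begin{theorem}\label{thm_Simple}
For every prime $\ell$, the projection of $\fh_\ell\otimes\Qb_\ell$ to each simple ideal of $\fm\otimes\Qb_\ell$ is a simple Lie algebra.
\end{theorem}

The paper is organized as follows. Section \ref{sect_Prel} collects the results we quote and a construction of Deligne. Section \ref{sect_Zero} proves a zero estimate for modular forms on partial Hecke orbits, and section \ref{sect_Simple} combines it with an auxiliary function to prove theorem \ref{thm_Simple}. In section \ref{sect_Roots} we deduce that the root datum of $H_\ell$ is independent of $\ell$. In section \ref{sect_Final} we prove a reciprocity law for the abelian part of $\rho_{\ell^\infty}$, modelled on the fundamental theorem of complex multiplication, and obtain theorem \ref{thm_Main}.

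\section{Preliminaries on monodromy groups}\label{sect_Prel}

We regard $K$ as a subfield of $\Qb\subset\CC$. We put $V=H_1(A(\CC),\Q)$ and $M=\MT(A)\subset\GL(V)$, and we write $\mu$ for the Hodge cocharacter. For a place $v$ of good reduction, $X_v$ denotes the subgroup of $\Qb^\times$ generated by the eigenvalues of the Frobenius $\pi_v$.

\subsection{Known results}

\begin{theorem}\label{thm_Known}
Statements (a)--(f) hold as soon as $K$ contains a certain number field depending on $A$. Statement (g) holds after a further finite extension of any such $K$.
\begin{enumerate}
\item[(a)] \cite{SerreIV,Faltings,Bogomolov,DeligneHodge} The group $H_\ell$ is a connected reductive subgroup of $M_{\Q_\ell}$. It contains the homotheties and has the same commutant as $M_{\Q_\ell}$ in $\operatorname{End}(V_\ell A)$. The group $G_{\ell^\infty}$ is open in $H_\ell(\Q_\ell)$.
\item[(b)] \cite[Corollary 5.11]{Pink} The simple ideals of $\fh_\ell\otimes\Qb_\ell$ are of classical type, and their nonzero highest weights on $V\otimes\Qb_\ell$ are minuscule.
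\item[(c)] (\cite{Blasius}; see \cite[\S6]{Commelin}) Identify $\CC$ with $\Qb_\ell$. Every $\operatorname{Aut}(\CC)$-conjugate of $\mu$ is conjugate under $M(\Qb_\ell)$ to a cocharacter of $H_\ell$, namely a Hodge-Tate cocharacter.
\item[(d)] (Serre; see \cite[Theorem 1.2]{LP97}) For $v$ in a set of density one, $X_v$ is torsion-free, and $\pi_v$ generates a Zariski-dense subgroup of a maximal torus of $H_\ell$ for every $\ell$ prime to $v$.
\item[(e)] \cite{KZ} If $v$ is a place of good reduction and odd residue characteristic, the semisimple conjugacy class of $\pi_v$ in $M(\Qb_\ell)$ is defined over $\Q$ and does not depend on $\ell$, for $\ell$ prime to $v$.
\item[(f)] (\cite{Wintenberger}, \cite[Theorem 1.2]{Zywina}) For large $\ell$ the group scheme $\mathcal H_\ell$ is reductive, and $[\mathcal H_\ell(\Z_\ell):G_{\ell^\infty}]$ is bounded independently of $\ell$.
\item[(g)] \cite{SerreInd} The adelic image is the product of the groups $G_{\ell^\infty}$.
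\end{enumerate}
\end{theorem}

We always assume (a)--(f), and we let $\mathcal V$ be the set of places as in (d) that have odd residue characteristic.

\subsection{Deligne's construction}

The Lie algebra $\fm^{\mathrm{der}}_\R$ is an inner form of a compact one. Hence complex conjugation preserves each simple ideal of $\fm_{\Qb}$ and takes each of its representations to the dual. In particular these ideals are defined over totally real fields. No $\Q$-simple ideal of $\fm$ is compact over $\R$.

Every irreducible constituent of $V_{\Qb}$ is, as a representation of $\fm^{\mathrm{der}}_{\Qb}$, a tensor product of nontrivial irreducible representations of some of the simple ideals. We call these representations the \emph{tensor factors} of $V$. The next lemma is a form of \cite[2.3.10]{DeligneShimura}, which was applied to monodromy groups in \cite{Vasiu,Commelin}.

\begin{lemma}\label{lemma_Deligne}
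Let $W$ be a tensor factor, belonging to the simple ideal $\fm_1$.
\begin{enumerate}
\item There is an abelian variety $A'$ over $\Qb$ such that $\MT(A\times A')\to M$ is an isomorphism on derived Lie algebras, and the constituents of $H_1(A',\Qb)$ under $\fm^{\mathrm{der}}$ are the Galois conjugates of $W$.
\item If $W\otimes\Qb_\ell$ is self-dual under the projection of $\fh_\ell$ to $\fm_1\otimes\Qb_\ell$, for some $\ell$ and some embedding $\Qb\to\Qb_\ell$, then $W$ is self-dual under $\fm_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $F_1$ be the field of definition of $\fm_1$, and let $\mathfrak s=\operatorname{Res}_{F_1/\Q}\fm_1$ be the corresponding ideal of $\fm$. Let $W_0$ be the irreducible representation of $\fm_1$ over $F_1$ that contains $W$ over $\Qb$. The centre $F_2$ of its commutant is totally real or CM. Put $V'=W_0\otimes_\Q\Q(i)$, and decompose $V'_\CC$ according to the embeddings $\tau$ of $F_2$ and $\epsilon$ of $\Q(i)$.

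Let $\mu_{\mathfrak s}$ be the component of $d\mu$ in $\mathfrak s_\CC$. On the $(\tau,\epsilon)$-part it acts either by zero or with two eigenvalues $a_\tau$ and $a_\tau-1$. Define $z\in F_2\otimes\Q(i)\otimes\CC$ to be $1-a_\tau$ in the second case. In the first case let it be $1$ or $0$ according as $\epsilon(i)=i$ or $-i$. Then $\mu'=\mu_{\mathfrak s}+z$ is a projector with $\mu'+\overline{\mu'}=1$, so it defines a Hodge structure of type $\{(-1,0),(0,-1)\}$ on $V'$. This Hodge structure is polarizable, since its Weil operator induces a Cartan involution on $\mathfrak s_\R$ and $F_2\otimes\Q(i)$ is a CM algebra \cite[1.1.18]{DeligneShimura}. Let $A'$ be a corresponding abelian variety.

The Lie algebra of $\MT(A\times A')$ surjects onto $\fm$. It is contained in the algebra of pairs $(x,x_{\mathfrak s}+y)$ with $x\in\fm$ and $y\in F_2\otimes\Q(i)$. This gives the assertion on derived algebras. The Shimura variety of $\MT(A\times A')$ therefore has finite fibres over that of $M$, so $A'$ is defined over $\Qb$.

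(2) By theorem \ref{thm_Known}(c), every conjugate of $\mu_{\mathfrak s}$ has symmetric eigenvalues on $W$. Thus all the $a_\tau$ equal $1/2$, and we may replace $F_2$ by $F_1$ in the last paragraph. One of the eigenspaces of $F_1\otimes\Q(i)$ on $V'_{\Qb}$ is $W_0\otimes_{F_1}\Qb$. It contains both $W$ and $\overline W\cong W^\vee$. By assumption these two submodules are isomorphic under the monodromy algebra of $A\times A'$. By theorem \ref{thm_Known}(a) they are isomorphic under its Mumford-Tate algebra.
\end{proof}

Call $A$ \emph{split} if $M^{\mathrm{der}}_{\Qb}$ is the direct product of its almost simple factors. Let $A_+$ be the product of $A$ and the varieties $A'$ attached to all the tensor factors. An element of the simply connected cover of $M^{\mathrm{der}}_{\Qb}$ acts trivially on $H_1(A_+,\Qb)$ if and only if each of its components does. So $A_+$ is split.

\section{A zero estimate on Hecke orbits}\label{sect_Zero}

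Fix a simple ideal of $\fm_{\Qb}$, with field of definition $F_1$. We now write $\fm_1$ for its form over $F_1$, and $M_1$ for the simply connected $F_1$-group with this Lie algebra. Let $F_1\subseteq F_0\subsetneq F$ be totally real number fields and $\lambda_1\ne\lambda_2$ be finite places of $F$. We assume:
\begin{equation}\label{eq_F}
\text{$F_0$ contains every proper subfield of $F$, and $\lambda_1,\lambda_2$ agree on $F_0$.}
\end{equation}

The group $\bL=\operatorname{Res}_{F/\Q}M_{1,F}$ acts on $V_F=V\otimes_\Q F$, and its image is normalized by $M$. Let $x_0$ be the given Hodge structure on $V_F$, and let $\mathcal D$ be its orbit under $\bL(\R)$. This is a Hermitian symmetric domain, of dimension $m>0$.

Put $L_1=M_1(F_{\lambda_1})$, a direct factor of $\bL(\Af)$. Fix a compact open subgroup $U^1$ of the complementary factor, so small that $\bL(\Q)\cap U^1L_1$ is neat. A \emph{level} is a group $U=U^1U_1$ with $U_1$ compact and open in $L_1$. The variety
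\[
Y_U=\bL(\Q)\backslash\mathcal D\times\bL(\Af)/U
\]
is smooth, and it is connected by strong approximation.

Let $\omega$ be the determinant of the Hodge bundle. A power of $\omega$ extends to an ample bundle on the Baily-Borel compactification. Sections of powers of $\omega$ extend too, since $F\ne\Q$ \cite{BB}. The degree of a closed subvariety $X\subseteq Y_U$ with respect to $\omega$ equals its volume $\int_Xc_1(\omega)^{\dim X}$ \cite{Mumford}.

\begin{proposition}\label{prop_Zero}
Let $U$ be a level. Let $\Sigma\subset L_1$ be a finite set containing $1$, with $|\Sigma^nU/U|\ge2^n$ for all $n$. There is a constant $c$ with the following property: if a nonzero section of $\omega^\delta$ on $Y_U$, with $\delta\ge2$, vanishes at $[x_0,a]$ for all $a\in\Sigma^n$, then $n\le c\log\delta$.
\end{proposition}

We shall intersect the zero locus with its Hecke translates, as in \cite{EY}, and study stabilizers as in \cite{Ullmo}. Call $\mathcal X\subseteq\mathcal D$ \emph{algebraic} if it is an irreducible analytic component of the preimage of a closed subvariety of some $Y_U$. For every $b\in L_1$ and every level $U'$, the image of $\mathcal X\times\{b\}$ in $Y_{U'}$ is then a closed irreducible subvariety. Let $\Gamma_{\mathcal X}$ be the stabilizer of $\mathcal X$ in $\bL(\Q)\cap U^1L_1$.

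\begin{lemma}\label{lemma_Bounded}
There is a constant $c_0>0$ such that $\Gamma_{\mathcal X}$ is bounded in $L_1$ and $\operatorname{vol}(\Gamma_{\mathcal X}\backslash\mathcal X)\geq c_0$ for every algebraic $\mathcal X\ne\mathcal D$ containing $x_0$.
\end{lemma}

\begin{proof}
We first prove boundedness. If $\mathcal X=\{x_0\}$, then $\Gamma_{\mathcal X}$ commutes with $M$, hence with $\fm\otimes F$. So it is central and finite.

Suppose $\dim\mathcal X>0$. The group $\Gamma=\Gamma_{\mathcal X}\cap U$ is the monodromy group of the smooth locus of the image of $\mathcal X$ in $Y_U$, and it is infinite. Let $\mathfrak r\neq0$ be the Lie algebra of its Zariski closure, a $\Q$-subalgebra of $\fm_1\otimes_{F_1}F$. It is normalized by $\Gamma_{\mathcal X}$, which commensurates $\Gamma$. By André's theorem \cite[Theorem 1]{Andre} it is also normalized by the generic Mumford-Tate group on $\mathcal X$, which contains $M$.

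Now $\fm$ acts through its projection onto $\fm_1$, and the operators $\operatorname{ad}\fm_1$ generate the ring $\operatorname{End}_{F_1}(\fm_1)$. So $\mathfrak r=\fm_1\otimes_{F_1}F'$ for some $F_1$-subspace $F'$ of $F$. As $\mathfrak r$ is a Lie algebra, $F'$ is closed under multiplication and is therefore a field.

If $F'\neq F$, then $F'\subseteq F_0$. In a basis of $\fm_1$, the matrices $\operatorname{Ad}\gamma$ for $\gamma\in\Gamma_{\mathcal X}$ then have entries in $F_0$. They are bounded at $\lambda_2$, hence at $\lambda_1$ by \eqref{eq_F}.

If $F'=F$, then $\Gamma$ is Zariski-dense in $\bL$. The Lie algebra of the stabilizer of $\mathcal X$ in $\bL(\R)$ is thus an ideal. It contains no noncompact simple factor, because the orbits of such a factor are dense in $Y_U$ by strong approximation. So $\Gamma_{\mathcal X}$ acts on $\mathcal D$ as a discrete group of isometries. Since $\Gamma\backslash\mathcal X$ has finite volume, $\Gamma$ has finite index in $\Gamma_{\mathcal X}$, which is again bounded.

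It follows that $\Gamma_{\mathcal X}$ lies in a level $U'$ with $U'_1$ maximal compact. The volume of $\Gamma_{\mathcal X}\backslash\mathcal X$ is the degree of the image of $\mathcal X$ in $Y_{U'}$. There are only finitely many such $U'$ up to conjugacy, so these degrees are bounded below.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop_Zero}]
Put $U_{(j)}=\bigcap_{a\in\Sigma^j}aUa^{-1}$. Its index in $U$ grows at most exponentially with $j$. Let $Z_j\subset Y_{U_{(j)}}$ be the set of points $[x,b]$ such that the given section vanishes at $[x,ba]$ for all $a\in\Sigma^j$. It is cut out by sections of $\omega^\delta$. By Bézout's inequality, the degrees of its irreducible components add up to at most $c_1^{j+1}\delta^m$, for a constant $c_1$.

For $j\le n$ the set $Z_j$ contains $[x_0,1]$. Let $d(j)$ be the largest dimension of a component of $Z_j$ through a point $[x_0,b]$ with $b\in L_1$. The function $d$ is non-increasing, with values in $\{0,\dots,m-1\}$. We claim that
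\begin{equation}\label{eq_Drop}
d(j)=d(j+j')\quad\Longrightarrow\quad c_0\,2^{j'}\le c_1^{j+1}\delta^m .
\end{equation}

Take a component of $Z_{j+j'}$ that realizes $d(j+j')$. It is the image of $\mathcal X\times\{b\}$, with $\mathcal X$ algebraic, $x_0\in\mathcal X$ and $b\in L_1$. For $a\in\Sigma^{j'}$, the image $X_a$ of $\mathcal X\times\{ba\}$ in $Y_{U_{(j)}}$ lies in $Z_j$, contains $[x_0,ba]$ and has dimension $d(j)$. So $X_a$ is a component of $Z_j$.

We have $X_a=X_{a'}$ exactly when $baU_{(j)}$ and $ba'U_{(j)}$ lie in the same $\Gamma_{\mathcal X}$-orbit. Moreover, the degree of $X_a$ is the cardinality of this orbit times $\operatorname{vol}(\Gamma_{\mathcal X}\backslash\mathcal X)$. The orbits in question cover the set $b\Sigma^{j'}U_{(j)}/U_{(j)}$, which has at least $2^{j'}$ elements. Lemma \ref{lemma_Bounded} now gives \eqref{eq_Drop}.

Set $j_0=0$ and $j_{i+1}=j_i+\lceil c_2(j_i+\log\delta)\rceil$, with $c_2$ a large constant. If $j_m\le n$, then \eqref{eq_Drop} gives $d(j_0)>\dots>d(j_m)$, which is impossible. Hence $n<j_m\le c\log\delta$.
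\end{proof}

\section{The simple factors of the monodromy group}\label{sect_Simple}

In this section we prove theorem \ref{thm_Simple}. Fix $\ell$, an embedding $\Qb\subset\Qb_\ell$ and a simple ideal $\fm_1$ as above. Let $\mathfrak p$ be the projection of $\fh_\ell\otimes\Qb_\ell$ to $\fm_1\otimes\Qb_\ell$. By theorem \ref{thm_Known}(a), the centralizer of $\mathfrak p$ in $\fm_1\otimes\Qb_\ell$ is zero. So $\mathfrak p$ is semisimple and nonzero. We assume for a contradiction that
\[
\mathfrak p=\fn\oplus\fn',\qquad\text{with $\fn$ simple and $\fn'\neq0$}.
\]
Let $\tilde\fn$ and $\tilde\fn'$ be the ideals of $\fh_\ell\otimes\Qb_\ell$ that map isomorphically onto $\fn$ and $\fn'$.

The Hecke operators coming from $\fn$ will give many algebraic points of small height, permuted by Galois. The ideal $\fn'$ will force all their reductions at one place into a subvariety whose monodromy is too small. The argument is in the spirit of the Lefschetz theorems of Nori \cite{Nori} and Bost \cite{Bost}.

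\subsection{The choice of data}

Fix $v\in\mathcal V$, of residue characteristic $p\ne\ell$, and extend it to $\overline K$. Let $\pi=\pi_v$, and let $\Omega\subset X_v$ be its set of eigenvalues. We identify $X_v$ with the character group of the maximal torus $T$ generated by $\pi$.

Declare $\alpha,\alpha'\in\Omega$ to be linked if some element of $\fn$ has a nonzero component from the $\alpha$-eigenspace to the $\alpha'$-eigenspace. The classes of the equivalence relation this generates are called \emph{blocks}. Let $C\subset\Qb[\pi]=\Qb^\Omega$ be the algebra of functions that are constant on blocks. Then $C\otimes\Qb_\ell$ is the commutant of $\fn$ in $\Qb_\ell[\pi]$. It does not commute with $\fm_1$, because it contains the coroots of $\tilde\fn'$. As $\fn$ preserves a polarization, $\alpha\mapsto\overline\alpha$ permutes the blocks. So $C$ is defined over a totally real field.

\begin{lemma}\label{lemma_Slopes}
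For every block $\Omega'$ there is a $p$-adic valuation of $\Qb$ for which no element of $\Omega'$ is a unit.
\end{lemma}

\begin{proof}
Normalize the $p$-adic valuations $\nu$ by $\nu(|\F_v|)=1$, so that $\nu(\Omega)\subset[0,1]$. Suppose that $0\in\nu(\Omega')$ for all $\nu$. By complex conjugation, also $1\in\nu(\Omega')$ for all $\nu$. In particular $|\Omega'|\ge2$. So $\fn$ acts nontrivially on some irreducible constituent of $V\otimes\Qb_\ell$ that has a weight $\alpha\in\Omega'$. Then $\fm_1$ acts faithfully on this constituent, and $\tilde\fn'$ acts nontrivially.

By theorem \ref{thm_Known}(b) there is a root $\beta$ of $\tilde\fn'$ with $\langle\alpha,\beta^\vee\rangle=-1$. The elements of $\Omega'$ differ by products of roots of $\tilde\fn$, so all of them pair to $-1$ with $\beta^\vee$. Therefore $\beta\Omega'\subseteq\Omega$, which forces $\nu(\beta)=0$ for all $\nu$. Thus $\beta$ has absolute value $1$ at every place, and it is a root of unity. This is impossible, as $X_v$ is torsion-free.
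\end{proof}

Choose a totally real field $F_0\supseteq F_1$ over which $C$ is defined, and such that $\fn$ is defined and split over the completion $k\subset\Qb_\ell$ of $F_0$. Let $N\subset M_{1,k}$ be the connected subgroup with Lie algebra $\fn$.

Let $f$ be a prime number larger than $[F_0:\Q]$ and $8g^2+1$. Let $\mathfrak q_1,\mathfrak q_2,\dots$ be the primes of $F_0$ above a completely split rational prime different from $\ell$. By weak approximation and Krasner's lemma there is a totally real extension $F/F_0$ of degree $f$ such that:
\begin{itemize}
\item the place with completion $k$ splits completely, into $\lambda_1,\dots,\lambda_f$;
\item $\mathfrak q_1$ is inert, and the other $\mathfrak q_i$ split completely.
\end{itemize}
Condition \eqref{eq_F} holds. Indeed, let $F'$ be a subfield of $F$ not contained in $F_0$. Then $F'F_0=F$, so $[F:F']<f$. The prime of $F'$ below $\mathfrak q_1\mathcal O_F$ therefore has residue degree $f$. So $\mathfrak q_1\mathcal O_F$ is the only prime above it, with local degree $1$, and $F'=F$.

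The trace of a polarization of $V$ is a polarization of $V_F$. Choose an $\mathcal O_F$-lattice $\Lambda\subset V_F$ that is self-dual for it. We get a principally polarized abelian variety $B$ with an action of $\mathcal O_F$, isogenous to a power of $A$. We enlarge $K$ so that all this is defined over $K$, which does not affect $\Q[\pi]$ or the blocks.

The algebra $C$ has a form $C_F\subset F\otimes\Q[\pi]$. Choose an endomorphism $s$ of the reduction $B_v$ that generates $C_F$ as a $\Q$-algebra. Put $\|s\|^2=\operatorname{Tr}(ss^\dagger)$, where $\dagger$ is the Rosati involution, and fix a prime $q>2\|s\|$ different from $2$, $p$ and $\ell$.

Let $U\subset\bL(\Af)$ be the stabilizer of $\Lambda$ at all primes other than $q$, and at $q$ a small subgroup acting trivially on $\Lambda/q\Lambda$. Put $Y=Y_U$. It maps by a finite morphism to the moduli space $\mathcal A$ of principally polarized abelian varieties of dimension $\dim B$ with full level $q$ structure. The image has a dense set of algebraic points, namely those isogenous to $B$, and $Y$ is finite étale over its normalization. So, after enlarging $K$, we may assume that $Y$, the morphism and the point $[x_0,1]$ are defined over $K$.

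We regard $\mathcal A$ as a scheme over $\mathcal O_K[1/q\ell]$, with universal abelian scheme $\mathcal B$. Let $\mathcal Y$ be the normalization of $\mathcal A$ in $Y$. It is finite over $\mathcal A$ and has dimension $m+1$. All implied constants below may depend on the data chosen so far.

\subsection{Reduction at $v$}

View $N(k)$ as a subgroup of $L_1=M_1(F_{\lambda_1})$. For $a\in N(k)$, let $B_a$ be the abelian variety at $[x_0,a]$. It is related to $B$ by a quasi-isogeny of $\ell$-power denominator that respects polarizations and level structures, and its Tate module is $a\Lambda_\ell$. As $s$ commutes with $a$, it is an endomorphism of the reduction of $B_a$. Let $Z_0\subset\mathcal A_{\F_v}$ be the Zariski closure of all these reductions.

\begin{lemma}\label{lemma_Proper}
The endomorphisms $s$ come from an endomorphism of $\mathcal B|_{Z_0}$, and $Z_0$ is proper over $\F_v$.
\end{lemma}

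\begin{proof}
Consider the endomorphisms of $\mathcal B$ that have norm $\|s\|$ and act on the level structure as $s$ does. They are parametrized by a finite unramified scheme over $\mathcal A_{\F_v}$. Two of them in the same geometric fibre differ by a multiple of $q$ of norm less than $q$, so they coincide. This scheme is therefore a closed subscheme of $\mathcal A_{\F_v}$, and it contains $Z_0$.

Suppose $Z_0$ is not proper. By the valuative criterion and semistable reduction, the fibre $B'$ of $\mathcal B$ at some generic point of $Z_0$ has split semistable, bad reduction over a complete discretely valued field. Let $\mathcal P\ne0$ be the period lattice in its Raynaud uniformization \cite{FC}. It is a $\Z[s]$-module, and $\mathcal P\otimes\Q_p$ is a quotient of the Tate module $V_pB'$ of geometric $p$-power torsion points. Hence there is a field factor $C'$ of $C_F$ such that every completion of $C'$ above $p$ occurs in $V_pB'$.

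On a dense open subset of $Z_0$ the $p$-rank is locally constant, and there $V_p$ is a local system. So every such completion also occurs in the $V_p$ of the reduction of some $B_a$, hence in $V_pB_v$. The eigenvalues of $\pi$ on $V_pB_v$ are $p$-adic units.

An $F_0$-embedding $C'\to\Qb$ singles out a block $\Omega'$, and its extensions to $F\otimes\Q[\pi]$ send $\pi$ into $\Omega'$. We have just shown that $\Omega'$ contains a unit for every $p$-adic valuation. This contradicts lemma \ref{lemma_Slopes}.
\end{proof}

Let $Z$ be the reduced preimage of $Z_0$ in $\mathcal Y$. It is projective over $\F_v$.

\subsection{A tower of covers}

Let $e_1,\dots,e_r$ be a $\Z_\ell$-basis of $\Lambda'=\bigoplus_{i=2}^f\Lambda_{\lambda_i}$. For $t\ge1$, let $\Delta_t$ and $G_t$ be the images of $U$ and of $\Gal(\overline K/K)$ in $\GL(\Lambda'/\ell^t\Lambda')$. The second group normalizes the first.

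For $a\in N(k)$, the point $[x_0,a]$ and the torsion points $\ell^{-t}e_1,\dots,\ell^{-t}e_r$ of $B_a$ define a point $Q_a$ of $\mathcal B^r[\ell^t]\times_{\mathcal A}\mathcal Y$. Let $\mathcal Y_t$ be the connected component that contains $Q_1$. The fundamental group of $Y_K$ acts on $\Lambda'/\ell^t\Lambda'$ through $\Delta_tG_t$. So $\mathcal Y_t\to\mathcal Y$ is an étale Galois cover with group $\Delta_tG_t$, which acts on $r$-tuples by matrix multiplication.

The component $Y_t$ of $\mathcal Y_{t,\CC}$ through $Q_1$ is the connected Shimura variety of level $\ker(U\to\Delta_t)$. It has degree $|\Delta_t|$ over $Y$. It contains every $Q_a$, because $a$ acts trivially on $\Lambda'$.

Let $Z_t\subset\mathcal Y_t\times_{\mathcal Y}Z$ be the locus of tuples on which the endomorphism $s$ acts by a $G_t$-conjugate of its matrix on $\Lambda'/\ell^t\Lambda'$. This locus is open and closed, so $Z_t\to Z$ is finite étale.

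\begin{lemma}\label{lemma_Small}
The reduction at $v$ of every Galois conjugate of every $Q_a$ lies in $Z_t$. The geometric fibres of $Z_t\to Z$ have $O(\ell^{-t}|\Delta_t|)$ points.
\end{lemma}

\begin{proof}
Let $\sigma$ be an element of the Galois image. It normalizes $N$, since $H_\ell$ is connected. It sends $(B_a,(\ell^{-t}e_i))$ to $(B_{\sigma a\sigma^{-1}},(\ell^{-t}\sigma e_i))$. On the reduction of the latter tuple, $s$ acts by the matrix of $\sigma^{-1}s\sigma$. This proves the first assertion.

For the second, let $o_t$ be the number of $\Delta_t$-conjugates of $s$ modulo $\ell^t$. A fibre is a union of at most $|G_t|$ cosets of a centralizer of $s$ in $\Delta_tG_t$. So it has at most $|G_t|^2|\Delta_t|/o_t$ points. The lattice $\Lambda'$ is commensurable with a power of $T_\ell A$, hence $|G_t|\ll\ell^{4g^2t}$.

At each $\lambda_i$, the element $s$ generates $C_F\otimes_FF_{\lambda_i}$, which does not commute with $\fm_1$. Choose a small $x\in\fm_1\otimes k$ with $[x,s]\ne0$. The map $y\mapsto\exp(yx)\,s\exp(-yx)$ on $\Z_\ell$ multiplies distances by a fixed nonzero constant, so it takes $\gg\ell^t$ values modulo $\ell^t$. The places $\lambda_2,\dots,\lambda_f$ contribute independently, and $o_t\gg\ell^{(f-1)t}$. The lemma follows because $f-1>8g^2$.
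\end{proof}

Choose an immersion of $\mathcal B^r$ into a product of two projective spaces over $\mathcal O_K[1/q\ell]$, with coordinates $(x_i)$ and $(y_j)$. We require that the $x_i$ give an immersion of $\mathcal A$ by a power of $\omega$. We also require that $\mathcal O(1,1)=\mathcal L\otimes\omega^b$, with $b>0$ and $\mathcal L$ symmetric and rigidified along the zero section. The bundle $\mathcal L^{\ell^{2t}}\cong[\ell^t]^*\mathcal L$ is trivial on $\mathcal B^r[\ell^t]$. Hence for
\[
D=2\ell^{2t}|\Delta_t|
\]
the bundle $\mathcal O(D,D)$ pulls back to $\omega^{bD}$ on $\mathcal Y_t$. Note that $\log D\ll t$.

\begin{lemma}\label{lemma_Count}
Let $\mathcal I_t$ be the ideal of $Z_t$ in $\mathcal Y_t$. For $J\ge D$, the group $H^0(\mathcal Y_t,\omega^{bD}\otimes\mathcal O/\mathcal I_t^J)$ is finite, and the logarithm of its order is $O(\ell^{-t}|\Delta_t|J^{m+1})$.
\end{lemma}

\begin{proof}
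Let $P\to Z$ be the projective completion of the normal cone of $Z$ in $\mathcal Y$. It is a projective $\F_v$-scheme of dimension at most $m+1$, independent of $t$. Since $\mathcal Y_t\to\mathcal Y$ is étale, the corresponding scheme for $Z_t$ is $P_t=P\times_ZZ_t$. The sheaf $\bigoplus_{j\le J}\mathcal I_t^j/\mathcal I_t^{j+1}$ injects into the direct image of $\mathcal O_{P_t}(J)$. It is therefore enough to bound $h^0(P_t,\mathcal O(J)\otimes\omega^{bD})$, which we do over $\overline\F_v$.

Choose a very ample bundle $\mathcal N$ on $P$ such that $\mathcal N(-1)$ and $\mathcal N\otimes\omega^{-b}$ are globally generated. The sheaf $\mathcal O_P$ has a finite filtration whose quotients are powers of $\mathcal N$ restricted to integral closed subschemes $P^{(i)}$. Our dimension is thus at most $\sum_{P'}h^0(P',\mathcal N^{2J+c})$. Here $c$ is a constant, and $P'$ runs over the irreducible components of the reduced schemes $P^{(i)}\times_ZZ_t$.

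An ample, globally generated line bundle on an integral projective variety has $h^0$ at most its degree plus the dimension of the variety. By lemma \ref{lemma_Small}, both the number of the $P'$ and the sum of their $\mathcal N$-degrees are $O(\ell^{-t}|\Delta_t|)$. The bound follows.
\end{proof}

\subsection{The auxiliary form}

We claim that there are $\gg|\Delta_t|D^m$ monomials of bidegree $(D,D)$ that are linearly independent on $Y_t$. Indeed, the image of $Y_t$ in $\mathcal B^r$ maps onto an $m$-dimensional subvariety of $\mathcal A$, with at least $|\Delta_t|$ points in each fibre. After renumbering the coordinates, its function field therefore has degree at least $|\Delta_t|$ over the purely transcendental field $\CC(x_1/x_{m+1},\dots,x_m/x_{m+1})$. A general bilinear form divided by $x_{m+1}y_1$ is a primitive element $\theta$. The functions
\[
\theta^j\prod_{i=1}^m(x_i/x_{m+1})^{n_i},\qquad j<|\Delta_t|,\quad\sum n_i\le D/2,
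\]
are linearly independent. Multiplied by $(x_{m+1}y_1)^D$, they become forms of bidegree $(D,D)$. This proves the claim.

Consider the linear combinations of these monomials with integer coefficients in $[0,e^D]$. The logarithm of their number is $\gg|\Delta_t|D^{m+1}$. Take $t$ large, and put $J=\lfloor c_3\ell^{t/(m+1)}D\rfloor$ with $c_3>0$ small. By lemma \ref{lemma_Count}, two of the combinations agree modulo $\mathcal I_t^J$. Their difference is a form $\Theta$ with integer coefficients of size at most $e^D$. It lies in $\mathcal I_t^J$ on $\mathcal Y_t$, and it does not vanish identically on $Y_t$.

As $N$ is split and semisimple, $N(k)$ contains a discrete free subgroup on two generators $a_1,a_2$. The set $\Sigma=\{1,a_1,a_2\}$ satisfies the hypothesis of proposition \ref{prop_Zero}.

Let $a\in\Sigma^n$ with $n\ge1$. There is an isogeny $B\to B_a$ of degree $e^{O(n)}$, so the Faltings height of $B_a$ is $O(n)$. The same is true of the Weil height of its moduli point \cite{Faltings}. By the Silverman-Tate theorem \cite[Theorem A.1]{DGH}, a torsion point in a fibre of $\mathcal B^r$ has Weil height $O(1+h)$, where $h$ is the height of the base point. So the image of $Q_a$ in our product of projective spaces has height $O(n)$, \emph{uniformly in $t$}.

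This image is defined over $K(B[\ell^\infty])$, which is unramified at $v$, and $Y\to\mathcal A$ has bounded fibres. Hence the field of definition of $Q_a$ has bounded ramification above $v$. At every place above $v$ the point $Q_a$ reduces into $Z_t$, by lemma \ref{lemma_Small}. In primitive coordinates, $\Theta(Q_a)$ is then divisible by the $J$-th power of a uniformizer. If $\Theta(Q_a)\ne0$, the product formula gives $J\ll Dn$.

Consequently $\Theta$ vanishes at $Q_a$ for all $a\in\Sigma^n$, where $n=\lfloor c_4\ell^{t/(m+1)}\rfloor$ and $c_4>0$ is a constant. The norm of $\Theta$ from $Y_t$ to $Y$ is a nonzero section of $\omega^{bD|\Delta_t|}$, and it vanishes at $[x_0,a]$ for all these $a$. Proposition \ref{prop_Zero} yields
\[
\ell^{t/(m+1)}\ll\log(bD|\Delta_t|)\ll t,
\]
which is false for large $t$. This proves theorem \ref{thm_Simple}.\qed

\section{The root datum, without the Mumford-Tate conjecture}\label{sect_Roots}

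For $v\in\mathcal V$, let $T_v$ be the $\Q$-torus with character group $X_v$, so that $\pi_v\in T_v(\Q)$. For $\ell$ prime to $v$, the torus $T_{v,\Q_\ell}$ is a maximal torus of $H_\ell$. An embedding $\iota:\Qb\to\Qb_\ell$ therefore makes $X_v$ into a root datum. This root datum has two \emph{markings}:
\begin{itemize}
\item by theorem \ref{thm_Simple}, each simple ideal $\fm_j$ of $\fm_{\Qb}$ singles out an irreducible component $R_j$ of the root system, and every component occurs in this way;
\item by theorem \ref{thm_Known}(a), the centre of the root datum is embedded in the centre of $M_{\Qb}$.
\end{itemize}

\begin{proposition}\label{prop_Roots}
The root datum on $X_v$ and its markings do not depend on $\ell$ or $\iota$. In particular, the roots and coroots are stable under $\Gal(\Qb/\Q)$.
\end{proposition}

\begin{proof}
By theorem \ref{thm_Known}(e) there is an embedding $T_{v,\Qb}\to M_{\Qb}$ whose base change by every $\iota$ is conjugate to the given one. It is thus enough to show that each $R_j$ is independent of $(\ell,\iota)$. The coroots are then determined by the trace form of $V$, which is a Weyl-invariant scalar product independent of $(\ell,\iota)$.

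Let $W$ be a tensor factor belonging to $\fm_j$. The set $\Omega_W\subset X_v\otimes\Q$ of its weights is independent of $(\ell,\iota)$. By theorem \ref{thm_Known}(a) and (b), it is the set of weights of a minuscule representation of the classical root system $R_j$. The shortest nonzero vectors of the root lattice are the short roots, and every root is a difference of two weights. So the short roots are the shortest nonzero differences of elements of $\Omega_W$. (Recovering short roots from weights is an idea of Larsen and Pink \cite{LP90}.)

If the short roots form a reducible system, then $R_j$ has type $B_n$ with $n\ge2$, and the long roots are the sums of two orthogonal short roots. Otherwise, either $R_j$ has only one root length, or it has type $C_n$ with $n\ge3$, the representation $W$ is the standard one, and the long roots are the doubles of the weights.

So $R_j$ can depend on $(\ell,\iota)$ in only one way: $W$ would be the standard representation of type $C_n$ for one choice and of type $D_n$ for another. By lemma \ref{lemma_Deligne}(2), $\fm_j$ would then preserve a nonzero bilinear form on $W$. This form would be both alternating and symmetric, which is absurd.
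\end{proof}

From now on we fix one embedding $\iota$ for each $\ell$. Write $\Psi_v$ and $\Psi_\ell$ for the marked based root data of $X_v$ and of $H_\ell$. They carry actions of $\Gal(\Qb/\Q)$ and of $\Gal(\Qb_\ell/\Q_\ell)$ respectively, which need not fix the markings. For $\ell$ prime to $v$ there is an equivariant marked isomorphism $\Psi_v\cong\Psi_\ell$. In particular all of these data are isomorphic to a single marked datum $\Psi$.

A minuscule representation is determined by its central character. Hence marked isomorphisms respect the weights of each constituent of $V_{\Qb}$, and also the cocharacter $w$ of homotheties.

Choose a marked isomorphism $\Psi_v\cong\Psi$ for each $v$, and let $\theta_v$ be the resulting action of $\Gal(\Qb/\Q)$ on $\Psi$. A prime $\ell$ not below $v$ splits completely in the fixed field of $\ker\theta_v$ if and only if the Galois action on $\Psi_\ell$ is trivial. So this field depends neither on $v$ nor on $K$. It lies in the field generated by the Weil numbers of $v$, hence in a Galois CM field $E$, which we fix. Each $\theta_v$ takes values in the finite group of automorphisms of $\Psi$ that preserve the weights of $V$. \emph{Only finitely many actions $\theta_v$ therefore occur.}

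Finally, we describe the group $O$ of marked automorphisms of $\Psi_\ell$. Let $H_i$ be the almost simple factors of $H^{\mathrm{der}}_\ell$ over $\Qb_\ell$, and let $O_i$ be the group of outer automorphisms of $H_i$ that are trivial on its centre. Then $O=\prod_iO_i$. The centre of $H_i$ is nontrivial by theorem \ref{thm_Known}(b), so $|O_i|\le2$. If $A$ is split, then $H_\ell^{\mathrm{der}}=\prod_iH_i$ over $\Qb_\ell$, because by theorem \ref{thm_Simple} the $H_i$ lie in products of disjoint sets of factors of $M^{\mathrm{der}}$.

\section{Description of the Galois representation}\label{sect_Final}

We enlarge $K$ so that it contains $E$, so that $A$ is semistable, and so that theorem \ref{thm_Known}(g) holds. We write $c$ for complex conjugation and put $T_E=\operatorname{Res}_{E/\Q}\mathbb G_m$.

\subsection{Abelianization and the reflex norm}

For a reductive group $H$, let $\pi_1(H)$ be the cocharacter lattice modulo the coroot lattice. We recall the abelianization map \cite{Kottwitz,Borovoi}.

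Let $P$ be a finitely generated $\Gal(E/\Q)$-module. Choose an exact sequence $0\to P_1\to P_0\to P\to0$, with $P_0$ torsion-free and $P_1$ free over the group ring. Let $S_1\to S_0$ be the tori with these cocharacter groups, so that $S_1$ is a power of $T_E$. Let $R$ be $\Q$ or $\Q_\ell$, or one of $\Z_\ell$, $\F_\ell$ with $\ell$ unramified in $E$. We put
\[
\mathcal C_P(R)=\operatorname{coker}\big(S_1(R)\to S_0(R)\big).
\]
The map $\mathcal C_P(\Z_\ell)\to\mathcal C_P(\Q_\ell)$ is injective, since $S_1\to S_0$ is finite.

Let $H$ be a reductive group over $R$, with an equivariant map $\pi_1(H)\to P$. Pulling back the exact sequence gives a central extension of $H$ by $S_1$ that maps to $S_0$. As $H^1(R,S_1)=0$, we obtain a homomorphism
\[
\ab:H(R)\to\mathcal C_P(R),
\]
functorial in $H$ and in $R$. An element $\kappa\in P$ defines a map from $\pi_1(T_E)=\Z[\Gal(E/\Q)]$ to $P$, whose image we denote by $\langle\kappa\rangle$. We call the resulting homomorphism $\Phi_\kappa:T_E(R)\to\mathcal C_P(R)$ the \emph{reflex norm} of $\kappa$.

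Over $\F_\ell$ there is a natural isomorphism $\mathcal C_P(\F_\ell)\cong P/(\ell\varphi-1)P$, where $\varphi$ is the Frobenius. By Lang's theorem, the image of $\ab$ is then the image of $\pi_1(H)$. If $\pi_1(H)=P$, the kernel of $\ab$ is the image of the $\F_\ell$-points of the simply connected cover of $H^{\mathrm{der}}$.

\subsection{A Shimura-Taniyama formula}

Let $P$ be the fundamental group of $\Psi$. It is a Galois module through each of the finitely many $\theta_v$, and we fix an exact sequence as above for each of these actions. Let $\mathcal V_0$ be the set of $v\in\mathcal V$ that are principal, of degree one and unramified over $\Q$. For $v\in\mathcal V_0$ we have the class $\ab(\pi_v)\in\mathcal C_P(\Q)$, obtained from $\pi_1(T_v)\to P$.

\begin{lemma}\label{lemma_ST}
Let $v\in\mathcal V_0$, and let $\xi$ be a generator of $v$. There exist $\kappa\in P$ and $u\in\mathcal C_P(\Q)$ such that
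\[
\ab(\pi_v)=u\cdot\Phi_\kappa(N_{K/E}\,\xi),\qquad\kappa+c\kappa=w,\qquad[P:\langle\kappa\rangle]<\infty.
\]
The triple $(\theta_v,\kappa,u)$ lies in a finite set independent of $v$ and $\xi$.
\end{lemma}

\begin{proof}
The residue characteristic $p$ splits completely in $E$, and $\varpi=N_{K/E}\,\xi$ generates the prime $\mathfrak p$ of $E$ below $v$. Each prime of $E$ gives a valuation map $S_0(E)=P_0\otimes E^\times\to P_0$, and hence a map $\mathcal C_P(\Q)\to P$. Let $\kappa$ be the valuation of $\ab(\pi_v)$ at $\mathfrak p$, and define $u$ by the formula in the statement.

Then $u$ has valuation zero above $p$. Let $S$ be a finite set of primes, independent of $v$, outside which $E$ is unramified and $\mathcal H_\ell$ is reductive. For $\ell\notin S\cup\{p\}$ we have $\pi_v\in\mathcal H_\ell(\Z_\ell)$. By functoriality $\ab(\pi_v)$ lies in $\mathcal C_P(\Z_\ell)$, so $u$ has valuation zero above $\ell$ as well. We may assume that $\mathcal O_E[1/S]$ is principal. Multiplying by an element of $S_1(\Q)$, we can then represent $u$ by an $S$-unit of $S_0$. So $u$ lies in a finitely generated group that depends only on $\theta_v$.

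Complex conjugation is central in the Galois groups of the splitting fields of $T_v$, $S_0$ and $S_1$. It therefore defines automorphisms of these tori over $\Q$, compatible with $\ab$. The eigenvalues of $\pi_v$ are Weil numbers, so $\pi_v\cdot c(\pi_v)=w(p)$. Taking valuations at $\mathfrak p$ gives $\kappa+c\kappa=w$.

Let $\chi\in\operatorname{Hom}(P,\Z)\subset X_v$. The number $\chi(\pi_v)$ is a unit away from $p$, and all its archimedean absolute values equal $p^{\langle\chi,w\rangle/2}$. Since $\kappa+c\kappa=w$, the same is true of
\[
\chi(\Phi_\kappa(\varpi))=\prod_{\tau\in\Gal(E/\Q)}\tau(\varpi)^{\langle\chi,\tau\kappa\rangle}.
\]
The two numbers also have the same valuations above $p$. So $\chi(u)$ is a root of unity for every $\chi$. The common kernel of the $\chi$ on $S_0$ is a torus isogenous to $S_1$, and we conclude that $u$ has finite order. This leaves finitely many possibilities for $u$.

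The integer $\langle\chi,\kappa\rangle$ is the $\mathfrak p$-adic valuation of $\chi(\pi_v)$. It is bounded independently of $v$, since the eigenvalues of $\pi_v$ have valuation in $[0,1]$. So $\kappa$ lies in a finite set. Finally, if $\chi$ vanishes on $\langle\kappa\rangle$, then $\chi(\pi_v)=\chi(u)$ is a root of unity, and $\chi$ is trivial because $X_v$ is torsion-free. Hence $\langle\kappa\rangle$ has finite index.
\end{proof}

\subsection{The reciprocity law}

For large $\ell$, put $\mathcal C_\ell=\pi_1(H_\ell)/(\ell\varphi-1)\pi_1(H_\ell)$, and let
\[
\eta_\ell:\Gal(\overline K/K)\to\mathcal H_\ell(\F_\ell)\xrightarrow{\ \ab\ }\mathcal C_\ell .
\]
The group $\mathcal C_\ell$ has order prime to $\ell$, and inertia at places not above $\ell$ acts unipotently. So $\eta_\ell$ factors through the ray class group modulo $\ell$. Restricting it to principal ideals gives a homomorphism $(\mathcal O_K/\ell)^\times\to\mathcal C_\ell$, which we also denote by $\eta_\ell$.

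Given an action $\theta$, a \emph{trivialization at $\ell$} is a marked isomorphism $\phi:\Psi\to\Psi_\ell$ that is equivariant for $\Gal(\Qb_\ell/\Q_\ell)$. For large $\ell$ it induces an isomorphism $\phi:\mathcal C_P(\F_\ell)\to\mathcal C_\ell$.

\begin{proposition}\label{prop_Reciprocity}
Suppose that $A$ is split. There is a pair $(\theta,\kappa)$, arising in lemma \ref{lemma_ST} from infinitely many $v$, such that for all large $\ell$ we have
\[
\eta_\ell=\phi_\ell\circ\Phi_\kappa\circ N_{K/E}\quad\text{on }(\mathcal O_K/\ell)^\times
\]
for some trivialization $\phi_\ell$.
\end{proposition}

\begin{proof}
Call \emph{types} the triples $(\theta,\kappa,u)$ that arise from infinitely many $v$. Say that a large prime $\ell$ is \emph{good} for a type if for every $y\in(\mathcal O_K/\ell)^\times$ there is a trivialization $\phi$, possibly depending on $y$, with
\begin{equation}\label{eq_Pointwise}
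\eta_\ell(y)=\phi\big(u\cdot\Phi_\kappa(N_{K/E}\,y)\big).
\end{equation}
If $v=(\xi)$ has this type and is prime to $\ell$, then \eqref{eq_Pointwise} holds for $y=\xi$. This follows from lemma \ref{lemma_ST} and the functoriality of $\ab$ for $T_{v,\Q_\ell}\subset H_\ell$.

Suppose that every type has infinitely many primes that are not good. There are finitely many types $\tau$, so we can choose distinct primes $\ell_\tau$ and classes $y_\tau$ modulo $\ell_\tau$ for which \eqref{eq_Pointwise} fails. By Chebotarev's theorem there are infinitely many $v=(\xi)$ in $\mathcal V_0$ with $\xi\equiv y_\tau\pmod{\ell_\tau}$ for all $\tau$. All but finitely many of them have some type $\tau$, and this is a contradiction at $\ell_\tau$.

So there is a type for which all large primes are good. Taking $y=1$ shows that $u$ is trivial in $\mathcal C_P(\F_\ell)$ for these primes.

It remains to make $\phi$ independent of $y$. Fix one trivialization $\phi_0$, put $\Phi=\phi_0\circ\Phi_\kappa\circ N_{K/E}$, and write $\mathcal C_\ell$ additively. The other trivializations are the $o\phi_0$, with $o\in O$ commuting with $\varphi$. Let $H_I$ run over the $\Q_\ell$-almost simple factors of $H_\ell^{\mathrm{der}}$. By section \ref{sect_Roots}, these $o$ form a product of groups $\langle o_I\rangle$ of order at most $2$, where $o_I$ acts trivially on $H_\ell/H_I$ and on the other factors.

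Thus $\delta_I=o_I-1$ maps $\pi_1(H_\ell)$ into $\pi_1(H_I)$ and kills $\pi_1(H_{I'})$ for $I'\ne I$. For $\epsilon_I\in\{0,1\}$ we therefore have
\[
\prod_Io_I^{\epsilon_I}=1+\sum_I\epsilon_I\delta_I\quad\text{on }\pi_1(H_\ell).
\]
As $A$ is split, the torsion subgroup of $\pi_1(H_\ell)$ is $\bigoplus_I\pi_1(H_I)$. The operator $\ell\varphi-1$ is injective modulo torsion. So the images $\mathcal C_I$ of the $\pi_1(H_I)$ in $\mathcal C_\ell$ are in direct sum.

By \eqref{eq_Pointwise} we can now write $\eta_\ell-\Phi=\sum_Id_I$, where $d_I$ is a homomorphism with values in $\mathcal C_I$ and $d_I(y)\in\{0,\delta_I\Phi(y)\}$ for each $y$. No group is the union of two proper subgroups, so $d_I=0$ or $d_I=\delta_I\Phi$. Hence $\eta_\ell=o\Phi$ for a single $o$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of theorem \ref{thm_Main}]
Suppose first that $A$ is split, and take $(\theta,\kappa)$ as in proposition \ref{prop_Reciprocity}. Since $\theta$ arises from infinitely many $v$, there is a trivialization $\phi_\ell$ at every prime. For large $\ell$ we use the one given by the proposition.

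Let $G^*$ be the quasi-split $\Q$-group attached to $(\Psi,\theta)$. Through $\phi_\ell$, the group $H_\ell$ is an inner form of $G^*_{\Q_\ell}$. Its class in $H^1(\Q_\ell,G^{*\mathrm{ad}})$ is trivial for large $\ell$, by theorem \ref{thm_Known}(f). By \cite[Proposition 2.6]{Kottwitz}, a family of local classes comes from a global class if and only if their images in the coinvariants $\pi_1(G^{*\mathrm{ad}})_{\Gal(\Qb/\Q)}$ add up to zero.

We are free to choose the real class. Complex conjugation acts by $-1$ on the roots in $X_v$, since they have absolute value $1$. So $G^{*\mathrm{ad}}_\R$ has a compact maximal torus $T$. The group $H^1(\R,T)=\pi_1(T)/2\pi_1(T)$ surjects onto the coinvariants, so the sum can be made zero. We obtain a $\Q$-group $G'$ and isomorphisms $G'_{\Q_\ell}\cong H_\ell$ inducing $\phi_\ell$, for all $\ell$. For large $\ell$ both groups have quasi-split reductive models with the same based root datum, and we choose the isomorphism over $\Z_\ell$.

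Let $\bG\to G'$ be the central isogeny with $\pi_1(\bG)=\langle\kappa\rangle$. Let $\mathcal F$ be its kernel, and let $\varrho_\ell$ be the composite $\bG_{\Q_\ell}\to H_\ell$. The cocharacter $w$ lifts to $\bG$, because its class $\kappa+c\kappa$ lies in $\langle\kappa\rangle$. Marked isomorphisms respect the weights of $V$, so part (1) holds.

Let $\ell$ be large. Both $G_{\ell^\infty}$ and $\varrho_\ell(\bG(\Z_\ell))$ have index less than $\ell$ in $\mathcal H_\ell(\Z_\ell)$, so they contain all its pro-$\ell$ subgroups. The $\F_\ell$-points of a simply connected semisimple group are generated by unipotent elements. Hence both groups contain the kernel of $\mathcal H_\ell(\Z_\ell)\to\mathcal C_\ell$, and it suffices to compare their images in $\mathcal C_\ell$.

The image of $\varrho_\ell(\bG(\Z_\ell))$ is the image of $\phi_\ell(\langle\kappa\rangle)$. The norm $(\mathcal O_K/\ell)^\times\to(\mathcal O_E/\ell)^\times$ is surjective, so by proposition \ref{prop_Reciprocity} this is also $\eta_\ell((\mathcal O_K/\ell)^\times)$. The quotient of the full image of $\eta_\ell$ by this subgroup corresponds to a subfield of $K(A[\ell])$ that lies in the Hilbert class field of $K$. By theorem \ref{thm_Known}(g) it is trivial for all but finitely many $\ell$. This proves (2).

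For general $A$, apply the above to the split variety $A_+$ of section \ref{sect_Prel}, obtaining a group $\bG_+$. Let $\bG_+$ act on the summand $V_\ell A$ of $V_\ell A_+$. The kernel is central, because $A$ and $A_+$ have the same derived Mumford-Tate algebra. It is cut out by the weights of $V$, which form a Galois-stable set independent of $\ell$. So the kernel is a $\Q$-subgroup $\mathbf K$ independent of $\ell$. Put $\bG=\bG_+/\mathbf K^0$ and $\mathcal F=\mathbf K/\mathbf K^0$. For large $\ell$, the map $\bG_+(\Z_\ell)\to\bG(\Z_\ell)$ is surjective by Lang's theorem. The map $\bG_+/\mathbf K\to\mathcal H_\ell$ is a homomorphism of reductive $\Z_\ell$-groups and an isomorphism on generic fibres, so it is an isomorphism. Parts (1) and (2) follow for $A$.

Finally, (3) follows from (2) and theorem \ref{thm_Known}(a) and (g).
\end{proof}

\begin{proof}[Proof of corollary \ref{cor_Main} and theorem \ref{thm_Degrees}]
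For large $\ell$ the isogeny $\bG_{\Z_\ell}\to\mathcal H_\ell$ is étale. It is therefore bijective on the kernels of reduction modulo $\ell$, and its kernel on $\Z/\ell^n\Z$-points is $\mathcal F(\F_\ell)$. Isogenous connected groups over $\F_\ell$ have the same number of rational points. This gives (1).

If $\mathcal F$ is nontrivial, then $\mathcal F(\F_\ell)$ is nontrivial for infinitely many $\ell$. If it is trivial, then $G_{\ell^\infty}=\mathcal H_\ell(\Z_\ell)$ for large $\ell$. Together with theorem \ref{thm_Main}(3), this gives (2). Any compact open subgroup of $\bG(\Af)$ contains the image under $w$ of an open subgroup of $\widehat\Z^\times$, which gives (3).

For theorem \ref{thm_Degrees}, take $d=\dim\bG$ and a Galois number field that splits $\bG$ and contains the coordinates of the points of $\mathcal F$. We have $|\bG(\Z/\ell^n\Z)|=\ell^{(n-1)d}|\bG(\F_\ell)|$. The order $|\bG(\F_\ell)|$ is the value at $\ell$ of a monic polynomial of degree $d$. This polynomial and the integer $|\mathcal F(\F_\ell)|$ depend only on the Frobenius class of $\ell$.
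\end{proof}

\end{document}
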